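\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Int}{int}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem*{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\title{The Volume Obstruction to Stabilized Symplectic Embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Multiplying two symplectic domains by $\C^N$ removes the volume obstruction to embedding one in the other. We prove that the obstruction survives, in every dimension, once the source contains a cube larger than an explicit size. The source may be any convex toric domain, and the targets include balls, cubes and rational ellipsoids. For balls the size of the cube is optimal.
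\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Give $\C^k$ its standard symplectic form $\omega$, and let $\mu(z)=(\pi|z_1|^2,\dots,\pi|z_k|^2)$. A \textit{convex toric domain} is a set $X=\mu^{-1}(\Omega)$, where $\Omega\subset\R^k_{\geq0}$ is closed and convex, has nonempty interior, and contains the box $\prod_j[0,r_j]$ whenever it contains $r$. The Euclidean volume $\vol(X)$ equals that of $\Omega$. The basic examples are the polydisc and the ellipsoid,
\[ P(a_1,\dots,a_k)=\{\pi|z_j|^2\leq a_j \text{ for all } j\},\qquad E(a_1,\dots,a_k)=\Big\{\sum_j \pi|z_j|^2/a_j\leq1\Big\}, \]
where $0<a_1\leq\dots\leq a_k\leq\infty$. The ball is $B^{2k}(R)=E(R,\dots,R)$. The \textit{diagonal} of $X$ is
\[ \delta(X)=\sup\{a \mid P(a,\dots,a)\subset X\}. \]
We write $\one=(1,\dots,1)$, and $|w|$ for the sum of the entries of a vector $w$ of nonnegative integers.

\begin{definition}
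A \textit{Fano domain} is a bounded domain $Y=\mu^{-1}(\Lambda)$ with
\[ \Lambda=\{r\in\R^k_{\geq0}\mid \langle w_i,r\rangle\leq|w_i|+1 \text{ for } i=1,\dots,l\}, \]
where the \textit{defining vectors} $w_1,\dots,w_l\in\Z^k_{\geq0}$ are nonzero.
\end{definition}

The ball $B^{2k}(k+1)$ and the cube $P(2,\dots,2)$ are Fano domains. So is any product of Fano domains, and so is a suitable multiple of any bounded ellipsoid whose capacities have rational ratios.

\begin{notation}
As in \cite{Irvine}, we write $U\hookrightarrow V$ if each compact subset of the interior of $U$ embeds symplectically in $V$.
\end{notation}

The stabilized embedding problem asks when $X\times\C^N\hookrightarrow Y\times\C^N$. Guth \cite{Guth}, answering a question of Hofer, showed that this can happen even if $X$ has infinite volume and $Y$ is bounded. (See \cite{AM} for a related failure of non-squeezing in the middle dimensions.) Our main theorem says that a loss of volume is possible only below a definite threshold.

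\begin{theorem}[Main theorem]
Let $k\geq2$ and $N\geq0$. Let $X\subset\C^k$ be a convex toric domain and $Y\subset\C^k$ a Fano domain. If
\[ X\times\C^N\hookrightarrow Y\times\C^N, \]
then either
\begin{itemize}
\item $\delta(X)\leq1$, or
\item $\vol(X)\leq\vol(Y)$.
\end{itemize}
More precisely, if $\delta(X)>1$, then $X$ is a subset of a Fano domain $Y'$ for which $\vol(Y)/\vol(Y')$ is a positive integer. When $Y=B^{2k}(k+1)$, the defining vectors $w$ of $Y'$ can be taken with $|w|+1$ divisible by $k+1$.
\end{theorem}

We first reduce the theorem to a compact statement. Suppose that $\delta(X)>1$, and exhaust the interior of $X$ by the compact convex toric domains with moment images $\lambda\big(\Omega\cap[0,(1-\lambda)^{-1}]^k\big)$, as $\lambda\uparrow1$. Eventually their diagonals exceed a fixed $\delta_0>1$. A Fano domain containing $P(\delta_0,\dots,\delta_0)$ has $|w|\leq1/(\delta_0-1)$ for all its defining vectors, so there are only finitely many such domains. If the theorem holds for the members of the exhaustion, then a single $Y'$ contains all of them, and hence contains $X$.

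From section \ref{fano} onward we may therefore assume that $X$ is compact, that $\delta(X)>1$, and that we are given a symplectic embedding
\begin{equation}\label{psi}
\psi\colon X\times P(3,\dots,3)\to \Int(Y)\times\C^N .
\end{equation}

Here is what the theorem says about ellipsoids.

\begin{cor}\label{ell}
Suppose that $E(a_1,\dots,a_k)\times\C^N\hookrightarrow E(b_1,\dots,b_k)\times\C^N$, and that $h>0$ is an integer multiple of every $b_j$. Then
\[ a_1\cdots a_k\leq b_1\cdots b_k \qquad\text{or}\qquad \sum_j\frac1{a_j}\geq\frac1h+\sum_j\frac1{b_j}. \]
In particular, if the target is $B^{2k}(R)\times\C^N$, then
\begin{equation}\label{means}
R\geq\min\Big\{(a_1\cdots a_k)^{1/k},\ \frac{k+1}{1/a_1+\dots+1/a_k}\Big\}.
\end{equation}
\end{cor}

\begin{proof}
Put $w=(h/b_1,\dots,h/b_k)$ and multiply all capacities by $(|w|+1)/h$, which makes the target ellipsoid a Fano domain. Then use $\delta(E(a_1,\dots,a_k))=(\sum_j1/a_j)^{-1}$.
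\end{proof}

The closest earlier result concerns $k=2$. It was the culmination of a series of papers that includes \cite{HK,Hind,CGH,CGHM}.

\begin{thm}[Hind \cite{Hind}; McDuff--Siegel \cite{MS}]\label{known}
Let $N\geq1$ and $a\geq 1$. Then $E(1,a)\times\C^N\hookrightarrow B^4(R)\times\C^N$ for $R=3a/(a+1)$. If $a\geq(7+3\sqrt5)/2$, no smaller $R$ is possible.
\end{thm}

The embedding is due to Hind. McDuff and Siegel prove its optimality by constructing singular plane curves with the help of scattering diagrams. Their lower bound is the case $k=2$ of (\ref{means}), because $(7+3\sqrt5)/2$ is the value of $a$ at which $\sqrt a$ overtakes $3a/(a+1)$. Our proof is independent of theirs, and it shows that folding is optimal in every dimension.

\begin{cor}\label{fold}
Let $N\geq1$, and suppose that $1/a_1+1/a_2=1$ and $a_1a_2/2\geq(k+1)^k/k!$. Let $X=E(a_1,a_2)\times P(1,\dots,1)\subset\C^k$. Then $X\times\C^N\hookrightarrow B^{2k}(R)\times\C^N$ if and only if $R\geq k+1$.
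\end{cor}

\begin{proof}
The embedding comes from Theorem \ref{known} and the inclusion $B^4(3)\times P(1,\dots,1)\subset B^{2k}(k+1)$. In the limiting case $a_1=1$, $a_2=\infty$ one uses the earlier embedding of Hind and Kerman \cite{HK}. If $R<k+1$, scaling by $(k+1)/R$ contradicts both alternatives of the main theorem.
\end{proof}

Thus the threshold $\delta(X)=1$ is optimal for the ball in every dimension: at the threshold, domains of infinite volume embed. We also obtain sharp results for polydiscs.

\begin{cor}\label{poly}
If $P(a_1,\dots,a_k)\times\C^N\hookrightarrow B^{2k}(R)\times\C^N$, then $R\geq(k-1)a_1+\min\{a_k,2a_1\}$. Consequently, for $N\geq1$ and $x\geq1$,
\[ P(1,\dots,1,x)\times\C^N\hookrightarrow B^{2k}(R)\times\C^N \quad\text{if and only if}\quad R\geq k-1+\min\{x,2\}. \]
\end{cor}

\begin{proof}
Scale so that $R=k+1$. We may assume $a_1>1$. Since $Y'$ is bounded, one of its defining vectors $w$ has a nonzero last entry, and $|w|\geq k$ by the divisibility statement. Hence
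\[ (k-1)(a_1-1)+(a_k-1)\leq\langle w,(a_1,\dots,a_k)-\one\rangle\leq1, \]
which is the asserted inequality. The matching embeddings are the inclusion and the limiting case of Corollary \ref{fold}.
\end{proof}

For $k=2$ and $N=0$ this obstruction is due to Hind and Lisi \cite{HL} and Hutchings \cite{Hutchings}. The form of the main theorem was suggested by Irvine's theorem \cite{Irvine}, according to which an embedding $P(1,x)\times\C^N\hookrightarrow P(a,b)\times\C^N$ forces either $a\geq2$ or $b\geq x$.

The main theorem is only a necessary condition, and it does not determine the whole stabilized embedding function of ellipsoids. When $k\geq3$, the Ekeland--Hofer capacities improve on (\ref{means}) for some ellipsoids and are weaker for others. For example, (\ref{means}) gives $R\geq(k+1)a/(a+1)$ for $E(1,a,\infty,\dots,\infty)$, and this beats those capacities for all but finitely many $a$. We do not know whether that bound is attained.

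The proof compares two Laurent polynomials. In section \ref{fano} we attach a polynomial $F_0$ to $Y$ and recover $\vol(Y)$ from the constant terms of its powers. In section \ref{torus} we use $\psi$ to build a monotone Lagrangian torus with a linear symmetry. In section \ref{potential} its holomorphic discs give a second polynomial $F$, whose exponents are constrained by $X$ and whose powers have the same constant terms as those of $F_0$. Sections \ref{cycles} and \ref{special} show that this forces the volume inequality. The disc count used in section \ref{potential} is established in section \ref{countproof}, which can be read right after its statement. It needs only regular moduli spaces of discs. Section \ref{bounded} treats sources that are not products.

The following parameters are fixed throughout.
\begin{itemize}
\item $k$ is half the dimension of $X$ and $Y$, and $n=k+N$.
\item $\Omega$ and $\Lambda$ are the moment images of $X$ and $Y$.
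\item $w_1,\dots,w_l$ are the defining vectors of $Y$. We extend them by zeros to vectors in $\Z^n$ when needed. For the ball we take $l=1$ and $w_1=\one$.
\item $m=n+l$ is the dimension of the Lagrangian torus.
\item $h_i$ is the maximum of $\langle w_i,\mu\circ\psi\rangle$. By (\ref{psi}), $h_i<|w_i|+1$.
\end{itemize}

\section{The Fano Domain}\label{fano}

In this section we express $\vol(Y)$ through the analytic continuation of a period integral.

Let $G=\sum a_\alpha x^\alpha$ be a Laurent polynomial in $k$ variables. Its \textit{exponents} are the $\alpha\in\Z^k$ with $a_\alpha\neq0$, and $\ct(G)=a_0$ is its constant term. We set
\[ \Delta_G=\{s\in\R^k\mid\langle\alpha,s\rangle\geq-1\text{ for all exponents }\alpha\},\qquad \Theta=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_k}{x_k}. \]
The \textit{period} of $G$ is the germ at $t=\infty$ of
\begin{equation}\label{period}
\Pi_G(t)=\int_C\frac{\Theta}{t-G}=(2\pi i)^k\sum_{K\geq0}\ct(G^K)\,t^{-K-1},
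\end{equation}
where $C$ is any torus on which all the $|x_j|$ are constant. As usual, $\Theta/dG$ denotes the Gelfand--Leray form on a regular level set of $G$.

To $Y$ we attach the polynomial
\[ F_0=x_1+\dots+x_k+x^{-w_1}+\dots+x^{-w_l},\qquad\text{for which}\qquad\Delta_{F_0}=\Lambda-\one. \]
In the coordinates $\log x_j$ on the positive orthant, $F_0$ has positive definite Hessian, and it is proper because $\Lambda$ is bounded. So it has a single critical point $x_*$ there, a nondegenerate minimum. This is Galkin's conifold point \cite{Galkin}. Put $t_*=F_0(x_*)$, and for $t>t_*$ define the real analytic function
\[ V(t)=\int_{\{x\in\R^k_{>0}\,\mid\,F_0(x)\leq t\}}\Theta . \]
In logarithmic coordinates, for large $t$, the region of integration lies between $-(\log t-\log(k+l))\Delta_{F_0}$ and $-(\log t)\Delta_{F_0}$. Therefore
\begin{equation}\label{Vgrowth}
V(t)=\vol(Y)\log^kt+O(\log^{k-1}t)\qquad\text{as }t\to\infty .
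\end{equation}

The next lemma is an instance of the Picard--Lefschetz formula \cite{Pham}.

\begin{lemma}\label{PL}
Consider a loop that starts at a large real number, approaches $t_*$ along a path close enough to the real axis, circles $t_*$ once at a small distance, and returns along the same path. Analytic continuation along this loop takes $\Pi_{F_0}$ to $\Pi_{F_0}\pm2\pi i\,V'$.
\end{lemma}

\begin{proof}
Take for $C$ the torus through $x_*$. On $C$ we have $\operatorname{Re}F_0\leq t_*$, and equality holds only at $x_*$ because $F_0$ contains the monomials $x_j$. So the integral (\ref{period}) is holomorphic for $\operatorname{Re}t>t_*$.

Choose holomorphic coordinates $u$ centered at $x_*$, real on the positive orthant, in which $F_0=t_*+\sum u_j^2$. The torus $C$ is tangent to $i\R^k$ at $x_*$. We may deform it so that it agrees with $i\R^k$ near $x_*$, while keeping $\operatorname{Re}F_0<t_*$ away from $x_*$. Up to sign and up to a function holomorphic near $t_*$, the period is then the Cauchy integral
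\[ \int_0^\epsilon\frac{\phi(s)\,ds}{t-t_*+s},\qquad \phi(s)=\int_{\{u\in i\R^k,\ |u|^2=s\}}\frac{\Theta}{dF_0}. \]
When $t$ crosses the interval $(t_*-\epsilon,t_*)$, this integral acquires the term $\pm2\pi i\,\phi(t_*-t)$. During the remaining half turn, the imaginary sphere in $\{F_0=t\}$ rotates into the real one. The integral of $\Theta/dF_0$ over the real sphere is $\pm V'(t)$.
\end{proof}

\section{A Lagrangian Torus}\label{torus}

Rather than compactify $Y$, we add one complex coordinate for each defining vector. This undoes the symplectic reduction that produces the compactification. Lifts of this kind are a familiar device; see \cite{Faisal} for a recent use.

Write $\T^m=\R^m/\Z^m$. For $v\in\Z^m$ and $\lambda\in S^1$, let $\lambda^v$ be the diagonal unitary matrix with entries $\lambda^{v_j}$. Consider the set of $(z,\rho,\varphi)\in\C^n\times\R^l\times\T^l$ with $\rho_i>\langle w_i,\mu(z)\rangle$ for all $i$. Put $\lambda_i=\exp(2\pi\sqrt{-1}\,\varphi_i)$, and define an embedding of this set in $\C^m$ by
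\[ \Xi(z,\rho,\varphi)=\Big(\lambda_1^{w_1}\cdots\lambda_l^{w_l}z,\ \Big(\lambda_i\sqrt{(\rho_i-\langle w_i,\mu(z)\rangle)/\pi}\Big)_{i=1}^l\Big). \]
In action-angle coordinates, $\Xi$ pulls the standard primitive back to $\sum r_j\,d\theta_j+\sum\rho_i\,d\varphi_i$, so it is symplectic. It turns translation in $\varphi_i$ into the linear circle action with weights $(w_i,e_i)\in\Z^n\times\Z^l$.

Now compose $\Xi$ with $\psi\times\mathrm{id}$, and use action-angle coordinates on the source of $\psi$. We obtain a symplectic embedding
\[ \Psi\colon \Big(U\times\T^m,\ \sum dp_j\wedge d\theta_j\Big)\to\C^m,\qquad U=\Int(\Omega)\times(0,3)^N\times\prod_{i=1}^l(h_i,\infty). \]
The set $U\subset\R^m$ is open and convex. Since $\delta(X)>1$, it contains the point
\[ p^0=(1,\dots,1,\,|w_1|+1,\dots,|w_l|+1). \]
We define $L=\Psi(\{p^0\}\times\T^m)$ and identify $L$ with $\T^m$. For $c\in\Z^m=H_1(L)=\pi_2(\C^m,L)$, put $A(c)=\langle c,p^0\rangle$.

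\begin{lemma}
The class $c$ has area $A(c)$ and Maslov index $2A(c)$. In particular $L$ is monotone.
\end{lemma}

\begin{proof}
It is enough to check the coordinate circles. Each of the first $n$ bounds the image of a coordinate disc in the source of $\psi$, which has area $1$ and Maslov index $2$. The $\varphi_i$-circle has area $\rho_i=|w_i|+1$. It is an orbit of a unitary circle action that preserves $L$ and whose weights sum to $|w_i|+1$, so its Maslov index is $2(|w_i|+1)$.
\end{proof}

\subsection{$J$-holomorphic discs}

All almost-complex structures on $\C^m$ will be compatible with $\omega$ and standard outside a compact set. We recall the usual count of discs of Maslov index two; see \cite{BC}.

Let $A(c)=1$. A $J$-holomorphic disc in class $c$ has the least possible area, so it is simple \cite{Lazzarini} and cannot bubble. For generic $J$, the discs in class $c$ with one boundary marked point form a closed $m$-manifold. We orient it using the framing of $TL$ by the coordinate vector fields of $\T^m$. The degree $n_c$ of its evaluation map to $L$ is independent of $J$, and it vanishes for all but finitely many $c$. If $n_c\neq0$, then $c$ is represented by a $J$-holomorphic disc for every $J$.

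For a product of circles of area one, $n_c$ is nonzero only on the $m$ coordinate classes, where it takes a common value $\pm1$ \cite{Cho}. We fix the overall sign so that this value is $1$.

The following is a version of the flux bounds in \cite{EGM,STV}. We include the short proof.

\begin{lemma}\label{flux}
If $n_c\neq0$, then $\langle c,p\rangle>0$ for every $p\in U$.
\end{lemma}

\begin{proof}
We may assume that $e=p-p^0$ is nonzero. The segment from $p^0$ to $p$ extends past both of its ends inside $U$. Hence there is a compactly supported function $\chi$ on $U$ with $\chi(p^0)=1$ and $d\chi(e)>-1$ everywhere.

Choose an inner product $g$ on $\R^m$ for which $e$ is a unit vector orthogonal to a fixed complementary hyperplane. If $g$ is large enough on that hyperplane, then the quadratic form
\[ Q(\xi)=g(\xi,\xi)+d\chi(\xi)\,g(e,\xi) \]
is positive definite at every point of $U$. Regard $g$ as a map from the $p$-directions to the $\theta$-directions, and choose $J$ so that $J(\xi,g\xi')=(-\xi',g\xi)$ near $\Psi(\operatorname{supp}\chi\times\T^m)$.

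The closed form $\omega'=\omega+d(\chi\langle e,d\theta\rangle)$ on $\C^m$ tames $J$. Indeed, over the support of $\chi$ its value on $(\xi,g\xi')$ and $J(\xi,g\xi')$ is $Q(\xi)+Q(\xi')$, and elsewhere it equals $\omega$. So a $J$-holomorphic disc in class $c$ has positive $\omega'$-area. By Stokes' theorem this area is $A(c)+\langle c,e\rangle=\langle c,p\rangle$.
\end{proof}

\section{The Disc Potential}\label{potential}

The \textit{disc potential} of $L$ is the Laurent polynomial in $m$ variables
\[ W=\sum_{A(c)=1}n_c\,\mathbf{x}^c . \]
We know very little about its individual coefficients. However, each linear symmetry of $L$ with nonnegative weights determines a coefficient of one of its powers.

\begin{thm}\label{count}
Let $L\cong\T^m$ be a Lagrangian torus in $\C^m$ on which each class $c$ has area $A(c)$ and Maslov index $2A(c)$. Suppose that $v\in\Z^m_{\geq0}$ and $c_0\in\Z^m$ have the following properties.
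\begin{itemize}
\item For each $\tau$, the matrix $(e^{2\pi i\tau})^v$ preserves $L$ and acts on it as translation by $\tau c_0$.
\item For some $j_0$ with $v_{j_0}>0$, the coordinate $z_{j_0}$ has no zeros on $L$.
\end{itemize}
Put $K=|v|$. Then the coefficient of $\mathbf{x}^{c_0}$ in $W^K$ is $K!/(v_1!\cdots v_m!)$.
\end{thm}

This is an analogue of Tonkonog's theorem \cite{Tonkonog}, which expresses the constant terms of the powers of a disc potential in a closed monotone manifold as Gromov--Witten invariants. We do not use that theorem, and we give a direct proof in section \ref{countproof}.

\begin{prop}\label{F}
There is a Laurent polynomial $F$ in $k$ variables such that
\begin{enumerate}
\item $\Pi_F=\Pi_{F_0}$;
\item $\Omega-\one\subset\Delta_F$;
\item each exponent of $F$ is either a basis vector $e_j$, or equals $-w$ for some nonzero $w\in\Z^k_{\geq0}$.
\end{enumerate}
If $Y$ is the ball, then $k+1$ divides $|w|+1$ for each such $w$.
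\end{prop}

\begin{proof}
Suppose that $n_c\neq0$. For $j>k$ the point $p^0+e_j$ lies in $U$, so Lemma \ref{flux} gives $1+c_j>0$. Thus $W$ is an ordinary polynomial in its last $N+l$ variables, and we can define
\[ F(x)=W(x_1,\dots,x_k,\underbrace{0,\dots,0}_{N},\underbrace{1,\dots,1}_{l}). \]

For $K\geq1$, the constant term of $F^K$ is the sum of the coefficients of $\mathbf{x}^{(0,d)}$ in $W^K$, taken over all $d\in\Z^l_{\geq0}$ with $\sum d_i(|w_i|+1)=K$. Theorem \ref{count} applies with $c_0=(0,d)$ and $v=\sum d_i(w_i,e_i)$, since the last $l$ coordinates have no zeros on $L$. It gives
\[ \ct(F^K)=\sum_d\frac{K!}{\prod_id_i!\ \prod_j\big(\sum_id_iw_{ij}\big)!}=\ct(F_0^K), \]
where $w_{ij}$ is the $j$th entry of $w_i$. This proves (1). In particular $\ct(F)=0$.

Each exponent $\alpha$ of $F$ comes from a class $c=(\alpha,0,d)$ with $n_c\neq0$. Apply Lemma \ref{flux} at points that differ from $p^0$ only in the first $k$ coordinates. We find
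\[ 1+\langle\alpha,r-\one\rangle\geq0\qquad\text{for all }r\in\Omega, \]
which is (2). Write $\alpha=\alpha^+-\alpha^-$ for the decomposition into positive and negative parts. Take $r_j=0$ where $\alpha_j>0$, and $r_j=\delta(X)$ elsewhere. Then $|\alpha^+|+(\delta(X)-1)|\alpha^-|\leq1$, and (3) follows. Finally, for the ball and $\alpha=-w$, the equation $A(c)=1$ reads $|w|+1=(k+1)d$.
\end{proof}

\section{Analysis of Cycles in the Level Sets of $F$}\label{cycles}

The polynomial $F$ is nonconstant. Otherwise it would be zero, while boundedness of $\Lambda$ implies $\ct(F_0^K)\neq0$ for some $K\geq1$. By \cite{Verdier}, there is a finite set $S\subset\C$ over whose complement $F\colon(\C^*)^k\to\C$ is a smooth locally trivial fibration. Write $Z_t=F^{-1}(t)$.

We have no control over the signs of the coefficients of $F$, nor over its degeneracies at infinity. The next proposition requires neither. Asymptotics of this kind are well known for particular cycles, such as positive real loci; see \cite{AGIS}.

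\begin{prop}\label{growth}
Let $\gamma_t\in H_{k-1}(Z_t;\Z)$ be a locally constant family of classes, defined for real $t\geq t_1$ with $t_1$ large. Put
\[ I(t)=\int_{t_1}^t\Big(\int_{\gamma_s}\frac{\Theta}{dF}\Big)ds . \]
If $\Delta_F$ is unbounded, then $I(t)=O(\log^{k-1}t)$. If $\Delta_F$ is bounded, then there is an integer $\nu$ such that
\[ I(t)=\nu\vol(\Delta_F)\log^kt+O(\log^{k-1}t). \]
\end{prop}

\begin{proof}
We use basic facts about semialgebraic sets, for which see \cite{BCR}. Increasing $t_1$ changes $I$ by a constant. By Hardt's theorem we may therefore assume that $F$ is semialgebraically trivial over $[t_1,\infty)$. Represent $\gamma_{t_1}$ by a compact semialgebraic cycle, and move it with the trivialization. This gives cycles $\gamma_t$ that sweep out a semialgebraic $k$-chain $\Gamma$. Its part $\Gamma_t$ over $[t_1,t]$ is compact, has boundary $\gamma_t-\gamma_{t_1}$, and satisfies $I(t)=\int_{\Gamma_t}\Theta$.

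Write $x_j=e^{u_j+i\theta_j}$ and $\Log(x)=u$. Semialgebraic functions of one variable grow at most polynomially, so
\begin{equation}\label{ubound}
|u|=O(\log t)\quad\text{on }\Gamma_t .
\end{equation}
Expand $\Theta=\bigwedge_j(du_j+i\,d\theta_j)$. A term with $q$ factors $du_j$ is a constant multiple of the pullback of the invariant volume form under a semialgebraic map $\Gamma\to\R^q_{>0}\times(S^1)^{k-q}$. Almost all fibers of this map are finite, with uniformly bounded cardinality. By (\ref{ubound}), the term contributes $O(\log^qt)$ to $I(t)$.

Only the term $du_1\wedge\dots\wedge du_k$ remains. Let $\nu_t(u)$ be the winding number of the $(k-1)$-cycle $\Log(\gamma_t)$ around $u\in\R^k$. For almost every $u$, the signed number of points of $\Gamma_t$ above $u$ is $\nu_t(u)-\nu_{t_1}(u)$. The function $\nu_{t_1}$ is bounded and has compact support. Hence the functions $\nu_t$ are uniformly bounded, they vanish outside balls of radius $O(\log t)$, and
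\[ I(t)=\int_{\R^k}\nu_t(u)\,du+O(\log^{k-1}t). \]

Put $\ell_\alpha(u)=\langle\alpha,u\rangle$ for each exponent $\alpha$ of $F$, and put $\ell_0=\log t$. In the equation $F(x)=t$, no term can be larger in modulus than all the others together. So there is a constant $M>0$, independent of $t$, such that the convex sets
\[ R_\alpha(t)=\{u\mid\ell_\alpha(u)>\ell_{\alpha'}(u)+M\text{ for all }\alpha'\neq\alpha\} \]
are disjoint from $\Log(Z_t)$. Here $\alpha$ and $\alpha'$ range over the exponents together with $0$. The function $\nu_t$ is constant on each of these sets, and it vanishes on those that are unbounded. There are three kinds of region to consider.
\begin{itemize}
\item The complement of all the $R_\alpha(t)$ lies in a fixed number of slabs of bounded width. It contributes $O(\log^{k-1}t)$.
\item For $\alpha\neq0$, the set $R_\alpha(t)$ omits the origin and is mapped into itself by dilations with factor at least one. It is therefore empty or unbounded, and contributes nothing.
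\item For large $t$, the set $R_0(t)$ is $-(\log t-M)\Int(\Delta_F)$. It contains the origin, so on it $\nu_t$ equals $\nu_t(0)$. This is an integer $\nu$ independent of large $t$, because the cycles $\Log(\gamma_t)$ vary continuously and avoid the origin. If $\Delta_F$ is unbounded then $\nu=0$.
\end{itemize}
Adding the three contributions proves the proposition.
\end{proof}

\section{Analysis of the Special Cycle}\label{special}

The volume of $Y$ was measured by the real spheres in the level sets of $F_0$. There is no reason for $F$ to have such spheres. We use monodromy to produce an integral cycle that plays their role.

\begin{thm}\label{ratio}
The polyhedron $\Delta_F$ is bounded, and $\vol(Y)/\vol(\Delta_F)$ is a positive integer.
\end{thm}

\begin{proof}
Choose a loop as in Lemma \ref{PL} that avoids the finite set $S$ and is based at a large real number $t_1$. Since $F$ is locally trivial along the loop, there is an isotopy of $(\C^*)^k$ that carries $Z_{t_1}$ to $Z_t$ as $t$ runs around it. Moving the torus $C$ of (\ref{period}) by this isotopy gives the analytic continuation of $\Pi_F$. Let $C'\subset(\C^*)^k\setminus Z_{t_1}$ be the final position of $C$.

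The cycle $C'-C$ is null-homologous in $(\C^*)^k$. By Leray's exact sequence
\[ H_{k-1}(Z_{t_1};\Z)\to H_k((\C^*)^k\setminus Z_{t_1};\Z)\to H_k((\C^*)^k;\Z), \]
it is homologous to the tube over an integral class $\gamma_{t_1}$. Extend this class to a locally constant family $\gamma_t$. By Leray's residue formula (see \cite{Pham} for both facts), continuation along the loop changes $\Pi_F$ by $\pm2\pi i\int_{\gamma_t}\Theta/dF$.

But $\Pi_F=\Pi_{F_0}$, so Lemma \ref{PL} gives
\[ \int_{\gamma_t}\frac{\Theta}{dF}=\pm V'(t). \]
This holds near $t_1$, and hence for all $t\geq t_1$ by analyticity. Integrate in $t$, and compare (\ref{Vgrowth}) with Proposition \ref{growth}. We find that $\Delta_F$ is bounded and that $\vol(Y)=|\nu|\vol(\Delta_F)$.
\end{proof}

\begin{proof}[Proof of the main theorem]
Since $\Delta_F$ is bounded, part (3) of Proposition \ref{F} shows that every $e_j$ is an exponent of $F$. Therefore
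\[ \Delta_F+\one=\{r\in\R^k_{\geq0}\mid\langle w,r\rangle\leq|w|+1\text{ for each of the remaining exponents }-w\}. \]
This is the moment image of a Fano domain $Y'$. It contains $X$ by part (2), and $\vol(Y)/\vol(Y')$ is a positive integer by Theorem \ref{ratio}. The statement about the ball is the last assertion of Proposition \ref{F}.
\end{proof}

\section{The Proof of Theorem \ref{count}}\label{countproof}

We study Gromov's inhomogeneous Cauchy--Riemann equation \cite{Gromov}, with a family of right-hand sides that is equivariant under rotations of the disc. Extracting algebraic identities from the bubbling of this equation is an idea of Fukaya \cite{Fukaya}. Comparing discs with their multiples by $z^v$ goes back to Givental \cite{Givental}. The argument has three steps.
\begin{itemize}
\item We describe the solutions of least area.
\item We climb from the constant discs to these solutions through one-dimensional moduli spaces, splitting off one disc of Maslov index two at each stage.
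\item We evaluate the resulting count in terms of $W^K$.
\end{itemize}

Let $D$ be the closed unit disc. For a map $f\colon(D,\partial D)\to(\C^m,L)$, write $[f]\in\Z^m$ for its class. Lift the boundary loop $s\mapsto f(e^{2\pi is})$ to a path $\tilde f\colon[0,1]\to\R^m$, and define the \textit{barycenter}
\[ \beta(f)=\int_0^1\tilde f(s)\,ds\ \in\T^m . \]
It has two properties that we need.
\begin{itemize}
\item[(B1)] Precomposing $f$ with rotation by $e^{2\pi i\tau}$ adds $\tau[f]$ to $\beta(f)$.
\item[(B2)] Suppose that a sequence converges in the sense of Gromov to $f$, with bubble trees of classes $b'_1,\dots,b'_q$ attached at $e^{2\pi i\tau_1},\dots,e^{2\pi i\tau_q}$. Then the barycenters converge to $\beta(f)-\sum\tau_jb'_j$.
\end{itemize}
For (B2), note that the lifts can be chosen uniformly bounded. They converge almost everywhere to a lift of the limiting loop with a jump of $b'_j$ inserted at $\tau_j$.

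All moduli spaces are oriented using the framing of $TL$. We call a sign \textit{universal} if it may depend on $v$ and $j_0$, but not on $L$ or on any homology class. Note that $A(c_0)=K$, since an orbit of the circle action has Maslov index $2K$.

\subsection{The equation}

Give $\C^K$ coordinates $\zeta_{js}$, for $1\leq j\leq m$ and $1\leq s\leq v_j$. Define $P_\zeta\colon D\to\C^m$ by
\[ P_\zeta(z)_j=\sum_{s=1}^{v_j}(\zeta_{js}\bar z)^s . \]
Then $P_\zeta(\lambda z)=P_{\bar\lambda\zeta}(z)$ for $\lambda\in S^1$. Our model equation, for pairs $(f,\zeta)$ with $f(\partial D)\subset L$, is
\begin{equation}\label{model}
\bar\partial f=\bar\partial P_\zeta .
\end{equation}

\begin{prop}\label{modelprop}
There is a constant $R_0$ such that $|\zeta|<R_0$ for all solutions of (\ref{model}). Every solution has $A([f])\geq-K$. The solutions with $A([f])=-K$ all lie in the class $-c_0$. They are given by
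\[ f(z)=(\bar z^{v_j}y_j)_j,\qquad \zeta_{js}^{\,s}=\begin{cases}y_j&s=v_j,\\0&s<v_j,\end{cases}\qquad y\in L . \]
\end{prop}

\begin{proof}
The map $f-P_\zeta$ is holomorphic. So the numbers $\zeta_{js}^{\,s}$ are Fourier coefficients of the loop $f|_{\partial D}$, and they are bounded because $L$ is compact. Since $\bar z=1/z$ on $\partial D$, the loop $z^vf(z)$ extends to a holomorphic disc. This disc has boundary on $L$ and class $[f]+c_0$. Its area $A([f])+K$ is nonnegative, and is zero exactly when the disc is a constant $y$.
\end{proof}

On the solutions of least area, the coordinate $\eta_0=\zeta_{j_0v_{j_0}}$ is bounded away from zero. Complete it to a linear coordinate system $\eta_0,\dots,\eta_{K-1}$ on $\C^K$, where each further $\eta_i$ is $\eta_0$ plus a small multiple of one of the other $\zeta_{js}$. We can then arrange that
\begin{equation}\label{halfplane}
\eta_0\neq0\quad\text{and}\quad\operatorname{Re}(\eta_i/\eta_0)>0\ \text{ for all }i
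\end{equation}
on these solutions.

We now perturb. Choose $J$ close to the standard complex structure and regular for discs of Maslov index two. Choose a smooth family of $\C^m$-valued one-forms $\sigma_\zeta$ on $D$, close to $dP_\zeta$, with $\sigma_0=0$ and $\lambda^*\sigma_\zeta=\sigma_{\bar\lambda\zeta}$ for $\lambda\in S^1$. From here on, a \textit{solution} is a pair $(f,\zeta)$ with
\begin{equation}\label{perturbed}
(df-\sigma_\zeta)^{0,1}_J=0,\qquad f(\partial D)\subset L,\qquad|\zeta|\leq R_0,\qquad A([f])\leq0 .
\end{equation}
The circle acts on solutions by $(f,\zeta)\mapsto(f(\lambda\,\cdot),\bar\lambda\zeta)$. For fixed $\zeta$ the equation has index $m+2A([f])$.

Solutions have uniformly bounded energy, and Gromov compactness applies. The only possible bubbles are $J$-holomorphic discs, and each lowers the area of the main component by at least one. If the perturbation is small enough, compactness and Proposition \ref{modelprop} therefore give the following. No solution has $|\zeta|=R_0$ or $A([f])<-K$. The solutions with $A([f])=-K$ form a compact set $\mathcal M$, lie in the class $-c_0$, and satisfy (\ref{halfplane}).

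Transversality is straightforward. The solutions with $\zeta=0$ are the constant discs, which are regular. The circle acts freely on $\C^K\setminus\{0\}$, so at any given $\zeta\neq0$ the form $\sigma_\zeta$ can be varied arbitrarily within equivariant families. These variations alone make the linearized equation surjective, so the variation of $f$ can be prescribed freely. In particular, the barycenter and the value of $f$ at a boundary point define a submersion on the universal moduli space. By the Sard--Smale theorem, we may assume that all the spaces below are regular, and that those of negative index are empty.

\begin{prop}\label{degree}
The space $\mathcal M$ is a closed oriented $m$-manifold, and $\beta\colon\mathcal M\to\T^m$ has degree $\pm v_1!\cdots v_m!$ with a universal sign.
\end{prop}

\begin{proof}
The dimension is $m-2K+2K=m$. The degree is unchanged by the small perturbation, so we compute it from (\ref{model}).

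First treat the numbers $u_{js}=\zeta_{js}^{\,s}$ as the parameters. The solutions $(f,u)$ in class $-c_0$ then form a copy of $L$, on which $\beta$ is a translation. They are regular. Indeed, multiplying boundary values by $z^v$ identifies the kernel of the linearization with the holomorphic discs having boundary in $T_yL$. These are constant, so the kernel has dimension $m$, which is the index.

The orientation of this kernel depends only on $v$ and on the frame of $T_yL$, regarded as an element of $GL_m(\C)$. The description of the kernel is valid for every frame, and $GL_m(\C)$ is connected. So the degree of this auxiliary problem is a universal sign. Returning to the parameters $\zeta$ multiplies it by the degree of the proper holomorphic map $\zeta\mapsto u$, which is $\prod_{j,s}s=\prod_jv_j!$.
\end{proof}

\subsection{The cobordisms}

Fix a point $y_0\in\T^m$. A \textit{label} is one of the finitely many classes $b$ with $A(b)=1$ that are represented by $J$-holomorphic discs. For a subset $I\subset\{1,\dots,K-1\}$, we let $\zeta$ range over the parameter space $\mathcal E_I$ described by
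\[ \eta_0\in[0,\infty),\qquad \eta_i=\varrho_i\exp(2\pi\sqrt{-1}\,\vartheta_i)\ \text{ for }i\in I,\qquad\eta_i=0\ \text{ for the other }i . \]
Here $\varrho_i\geq0$ and $\vartheta_i\in\R/\Z$, and the angle $\vartheta_i$ is retained even when $\varrho_i=0$. Thus $\mathcal E_I$ is an oriented manifold with corners, of dimension $2|I|+1$.

Given labels $\mathbf b=(b_i)_{i\in I}$ and one more label $b_0$, define two spaces of solutions with parameter in $\mathcal E_I$:
\begin{align*}
\mathcal N_I(\mathbf b)&=\Big\{(f,\zeta)\ \Big|\ [f]=-\sum_{i\in I}b_i,\quad\beta(f)=y_0+\sum_{i\in I}\vartheta_ib_i\Big\},\\
\mathcal B_I(\mathbf b;b_0)&=\Big\{(f,\zeta,\tau)\ \Big|\ [f]=-b_0-\sum_{i\in I}b_i,\quad\beta(f)=y_0+\tau b_0+\sum_{i\in I}\vartheta_ib_i\Big\},
\end{align*}
where $\tau\in\R/\Z$. The first has dimension $(m-2|I|)+(2|I|+1)-m=1$, and the second has dimension $0$.

Suppose that a sequence in one of these spaces bubbles at $q\geq1$ points, with bubbles of total area $\kappa\geq q$. By (B2), the main component solves a problem of the same kind with $q$ additional angular parameters. Its index is lower by $2\kappa-q$. This drop is at least $1$, with equality only for a single bubble of Maslov index two. Restricting to a boundary face of $\mathcal E_I$ also lowers the index by $1$.

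It follows that $\mathcal B_I(\mathbf b;b_0)$ is a finite set lying over the interior of $\mathcal E_I$. We may assume that, for each of its elements, $f(e^{2\pi i\tau})$ is a regular value of the evaluation map for discs of Maslov index two. Using signed counts, put
\[ B_I=\sum_{\mathbf b,\,b_0}n_{b_0}\Big(\prod_{i\in I}n_{b_i}\Big)\,\#\mathcal B_I(\mathbf b;b_0). \]

\begin{prop}\label{recursion}
We have $B_I=\pm|I|!$, where the sign depends only on $m$ and $|I|$.
\end{prop}

\begin{proof}
By the index count above, the boundary points and ends of the one-manifold $\mathcal N_I(\mathbf b)$ are of three types.

\textbf{Type 1:} $\eta_0=0$. If $I$ is empty, then $\zeta=0$ and there is exactly one such point, the constant disc at $y_0$. If $I$ is nonempty there are none. To see this, note that rotation by $e^{2\pi i\tau}$ subtracts $\tau$ from every $\vartheta_i$, and by (B1) it subtracts $\tau\sum b_i$ from $\beta(f)$. So the circle acts freely on the points of $\mathcal N_I(\mathbf b)$ with $\eta_0=0$. These points have $\zeta\neq0$ because their area is negative. They therefore form a regular space of dimension zero, which must be empty.

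\textbf{Type 2:} $\varrho_i=0$ for one $i\in I$. On renaming $\vartheta_i$ as $\tau$, we see that these points are the elements of $\mathcal B_{I\setminus\{i\}}(\mathbf b|_{I\setminus\{i\}};b_i)$. The pairs $(\varrho_i,\vartheta_i)$ can be permuted without changing orientations, so the sign of this identification is the same for all $i$.

\textbf{Type 3:} a single disc, in a class $b_0$ with $A(b_0)=1$, bubbles off at $e^{2\pi i\tau}$. By (B2), the limit is an element $(f,\zeta,\tau)$ of $\mathcal B_I(\mathbf b;b_0)$ together with a disc through $f(e^{2\pi i\tau})$.

For this type we use the standard gluing theorem for two regular discs that meet transversally at a boundary point (\cite{FOOO}, chapters 7 and 8). It says that the nearby smooth solutions are parameterized by the nodal solutions and a gluing length. The orientations agree up to a sign that does not depend on the classes, since $TL$ is framed and all Maslov indices are even. The barycenter extends continuously to infinite gluing length. So at a fixed large length, the signed count of solutions of the barycenter condition is the same as for the nodal solutions. These ends therefore contribute $\pm\sum_{b_0}n_{b_0}\#\mathcal B_I(\mathbf b;b_0)$.

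The contributions of the three types add up to zero. For empty $I$, this says that $B_\emptyset=\pm1$. For nonempty $I$, multiply by $\prod_{i\in I}n_{b_i}$ and sum over $\mathbf b$ to obtain
\[ B_I=\pm\sum_{i\in I}B_{I\setminus\{i\}} . \]
The proposition follows by induction on $|I|$.
\end{proof}

\begin{prop}\label{top}
Let $I=\{1,\dots,K-1\}$, and let $N_0$ be the coefficient of $\mathbf x^{c_0}$ in $W^K$. Then
\[ B_I=\pm\frac{v_1!\cdots v_m!}{K}\,N_0 \]
with a universal sign.
\end{prop}

\begin{proof}
The solutions that appear in $\mathcal B_I(\mathbf b;b_0)$ have area $-K$, so they belong to $\mathcal M$. In particular the space is empty unless $b_0+\dots+b_{K-1}=c_0$.

By (\ref{halfplane}), the subset $\mathcal M'\subset\mathcal M$ on which $\eta_0$ is real and positive is a closed hypersurface that meets each orbit of the circle action once. Up to a universal sign, $\#\mathcal B_I(\mathbf b;b_0)$ is the degree of the map
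\[ \mathcal M'\times\R/\Z\to\T^m,\qquad(f,\zeta,\tau)\mapsto\beta(f)-\tau b_0-\sum_{i\in I}\vartheta_ib_i . \]
Again by (\ref{halfplane}), each $\vartheta_i$ lifts to a real-valued function on $\mathcal M'$. So the last sum can be removed by a homotopy.

For any $b\in\Z^m$, let $d(b)$ be the degree of $(f,\zeta,\tau)\mapsto\beta(f)-\tau b$. Pulling back the invariant volume form of $\T^m$ shows that $d(b)$ is linear in $b$. By (B1), $d(c_0)$ is the degree of $\beta$ on $\mathcal M\cong\mathcal M'\times\R/\Z$. Averaging over permutations of the labels, we find
\[ \pm B_I=\sum_{b_0+\dots+b_{K-1}=c_0}n_{b_0}\cdots n_{b_{K-1}}\,d(b_0)=\frac{d(c_0)}K\,N_0 . \]
Now apply Proposition \ref{degree}.
\end{proof}

Propositions \ref{recursion} and \ref{top} give $N_0=\pm K!/(v_1!\cdots v_m!)$ with a universal sign. To find the sign, take $L$ to be the product of $m$ circles of area one, which satisfies the hypotheses with $c_0=v$. Its potential is $\mathbf x_1+\dots+\mathbf x_m$, so the sign is positive. This proves Theorem \ref{count}. \qed

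\section{Bounded Stabilizations}\label{bounded}

The stabilizing factors of the source entered the argument only through the fact that the points $p^0+e_j$, for $k<j\leq n$, lie in $U$. They need not be large, and the source need not be a product. We therefore obtain a non-squeezing theorem for $2k$-dimensional volume.

\begin{thm}
Let $2\leq k\leq n$, and let $Y\subset\C^k$ be a Fano domain. Let $\hat X\subset\C^n$ be a convex toric domain whose interior contains
\[ P(\underbrace{1,\dots,1}_{k},\underbrace{2,\dots,2}_{n-k}). \]
If $\hat X\hookrightarrow Y\times\C^{n-k}$, then the projection of $\hat X$ to the first $k$ coordinates has volume at most $\vol(Y)$.
\end{thm}

\begin{proof}
By exhaustion we may assume that $\hat X=\mu^{-1}(\hat\Omega)$ is compact and embeds in $\Int(Y)\times\C^{n-k}$. In section \ref{torus}, take $U=\Int(\hat\Omega)\times\prod(h_i,\infty)$. This set is convex and contains $p^0$ and all the points $p^0+e_j$ with $j>k$. So $F$ is defined as in Proposition \ref{F}, and it has the same period as $F_0$.

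The classes that contribute to $F$ have zero entries in positions $k+1,\dots,n$. Lemma \ref{flux} therefore places the projection of $\hat\Omega$ inside $\Delta_F+\one$. By Theorem \ref{ratio}, the latter has volume at most $\vol(Y)$.
\end{proof}

\end{document}
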